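\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\boldx}{{\bf x}}
\newcommand{\balpha}{{\boldsymbol\alpha}}
\newcommand{\defn}[1]{\emph{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title{Planarity and negative dependence\\
in the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the asymmetric simple exclusion process on $\ZZ$, started from
the step configuration. We prove that for all jump rates and at all
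times, the occupation variables are negatively associated and their
generating polynomials are Rayleigh. This answers a question of Liggett.
The polynomials need not be stable, and our substitute for stability is
planarity: for a random height function on a plane graph with
log-concave edge weights, the increments around the boundary are
negatively associated. A particular solution of the Yang--Baxter
equation exhibits the exclusion process as a limit of such models.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A probability distribution $\mu$ on $\{0,1\}^n$ is recorded by its
\defn{generating polynomial}
$f(\boldx)=\sum_\eta \mu(\eta)\,\boldx^\eta$, where
$\boldx^\eta := x_1^{\eta_1}\dotsm x_n^{\eta_n}$.
This polynomial is \defn{stable} if it has no zero whose coordinates
all lie in the open upper half plane. It is \defn{Rayleigh} if
\[
  \Delta_{ij}f := \partial_i f\cdot\partial_j f
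  - f\cdot\partial_i\partial_j f
\]
is nonnegative on $\RR_{\geq 0}^n$ for all $i\neq j$.
A family of random variables is \defn{negatively associated} if
$\Cov(F,G)\leq 0$ whenever $F$ and $G$ are bounded increasing functions
of two disjoint finite subfamilies. To impose an \defn{external field}
$\boldx\in\RR_{>0}^n$ is to replace $\mu(\eta)$ by
$\mu(\eta)\boldx^\eta/f(\boldx)$.
Borcea, Br\"and\'en and Liggett \cite{BBL} showed that stability implies
negative association, and that it continues to do so after imposing a
field and conditioning on some of the variables. This strengthened form
of negative association is the property CNA+ of Pemantle
\cite{Pemantle}.

One of the main applications in \cite{BBL} is to the exclusion process.
In the \defn{asymmetric simple exclusion process} (ASEP), each site of
$\ZZ$ holds at most one particle. A particle jumps one step right at
rate $p$ and one step left at rate $q$, and jumps to occupied sites are
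suppressed. Let $\eta_t(i)\in\{0,1\}$ be the number of particles at site
$i$ at time $t$. We start from the \defn{step} configuration
\[
   \cdots 1\,1\,1\,1\,0\,0\,0\,0 \cdots,
\]
in which $\eta_0(i)=1$ exactly when $i\leq 0$.
When $p=q$ the dynamics preserve stability \cite{BBL}, so $\eta_t$ is
negatively associated. Whether this remains true for the step when
$p\neq q$ is a question that, to our knowledge, originates with Liggett;
see \cite{Liggett02, Liggett10} for this circle of problems. As far as
we know, even the inequality $\Cov(\eta_t(i),\eta_t(j))\leq 0$, for all
$t$ and all $i \neq j$, has been open. Our main result settles the
question.

\begin{theorem}
\label{thm:asep}
Let $p,q,t\geq 0$, and let $\eta_t$ be ASEP started from the step
configuration. Then the variables $\eta_t(i)$, $i\in\ZZ$, are negatively
associated. Moreover, for every finite interval $I\subset\ZZ$, the law
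of $(\eta_t(i))_{i\in I}$ has a Rayleigh generating polynomial, and it
remains negatively associated after imposing any external field and
conditioning on the values of any of the variables.
\end{theorem}

There are two obstacles to adapting the symmetric proof. First, the
asymmetric dynamics do not preserve negative correlation. If we start
from a product measure with densities $\rho_i$, then the derivative of
$\Cov(\eta_t(0),\eta_t(1))$ at $t=0$ is
\[
  (\rho_1-\rho_0)\big(p\rho_0(1-\rho_1)-q\rho_1(1-\rho_0)\big),
\]
which can be positive when $p \neq q$. Second, for $p>q$ and $t$ large,
the polynomials in Theorem~\ref{thm:asep} are not all stable
(see Remark~\ref{rmk:notstable}).

There are asymmetric evolutions that do preserve stability. Purbhoo
\cite{Purbhoo} proved that totally nonnegative matrices act on
multiaffine polynomials as stability preservers, and deduced that the
Pl\"ucker coordinates of a point of the totally nonnegative Grassmannian
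are the coefficients of a stable polynomial. He also obtained
asymmetric analogues of the exclusion generators of \cite{BBL}.
(The generators of stability-preserving semigroups have since been
classified by Wei \cite{Wei}.) However, the ASEP generator differs from
an operator in Purbhoo's family by the diagonal term
$(p+q)\sum_i\eta(i)\eta(i+1)$.

What we retain from total nonnegativity is its planarity.
Call a function $w:\ZZ\to\RR_{\geq0}$ \defn{log-concave} if
$w(r)w(s)\leq w(r+1)w(s-1)$ for all $r<s$. Equivalently, the support of
$w$ is an interval on which $w(r+1)/w(r)$ is nonincreasing.
Consider a finite simple plane graph with vertex set $V$, whose outer
face is bounded by a cycle $v_0,v_1,\dots,v_n=v_0$. Give each edge an
orientation $u\to v$ and a log-concave function $w_{uv}$, and define the
weight of $h:V\to\ZZ$ to be
\[
   w(h) := \prod_{u\to v} w_{uv}\big(h(v)-h(u)\big).
\]
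Assume that the set of $h$ with $h(v_0)=0$ and $w(h)>0$ is finite and
nonempty, and choose $h$ from this set with probability proportional to
$w(h)$. We call this a \defn{planar height model}. Its \defn{boundary
increments} are $X_i := h(v_i)-h(v_{i-1})$.

\begin{theorem}
\label{thm:planar}
The boundary increments $X_1,\dots,X_n$ of a planar height model are
negatively associated.
\end{theorem}

Theorem~\ref{thm:planar} does not involve any dynamics. To apply it, we
realize the height function of ASEP at a fixed time as the top curve in
a stack of interacting lattice paths. A well-known realization of this
kind comes from Hall--Littlewood polynomials \cite{BBW}, but it is not
monotone in its boundary data \cite{CD}, so it is not a height model in
our sense. The stack can be deformed by a spin parameter without
changing the law of the top curve \cite{BMP}. We find a value of this
parameter for which the interaction factors into log-concave weights on
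the edges of a planar triangulation.

Section~\ref{sec:planar} contains the proof of
Theorem~\ref{thm:planar}. In Section~\ref{sec:asep} we construct the
height model, first for the stochastic six-vertex model, and deduce
Theorem~\ref{thm:asep}. Section~\ref{sec:misc} collects further
consequences: log-concavity of the ASEP current, negative association
for the increments of the Airy$_2$ process and the KPZ equation,
negative association for the steady state of ASEP between two
reservoirs, and a comparison with the totally nonnegative Grassmannian.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Planar height models}
\label{sec:planar}

The following example shows what Theorem~\ref{thm:planar} generalizes,
and why planarity is needed.

\begin{example}
If the graph is just the cycle, then $X_1,\dots,X_n$ are independent
log-concave variables conditioned to have sum zero. In this case
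Theorem~\ref{thm:planar} is due to Joag-Dev and Proschan \cite{JP}.
Now take $n=4$, and add the two crossing chords $v_0v_2$ and $v_1v_3$,
with weights that force $h(v_0)=h(v_2)$ and $h(v_1)=h(v_3)$. These
weights are log-concave, but now $X_1=X_3$, so the conclusion fails
unless $X_1$ is constant.
\end{example}

Fix a planar height model. For a nonempty set $S\subset V$ and
$g:S\to\ZZ$, let $Z(g)$ be the total weight of all $h:V\to\ZZ$ that
extend $g$. This is finite, and $Z(g+1)=Z(g)$. If $Z(g)>0$, let $\PP_g$
be the distribution on extensions of $g$ given by $w(h)/Z(g)$. We write
$\vee$ and $\wedge$ for pointwise maximum and minimum.

The next lemma is standard (see e.g.\ \cite{Sheffield}) and does not use
planarity. We derive it from the following case of the Ahlswede--Daykin
theorem \cite{AD}: if $w\geq0$ is a function on a distributive lattice
such that
\begin{equation}
\label{eqn:lattice}
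   w(h)\,w(h')\leq w(h\vee h')\,w(h\wedge h')
\end{equation}
for all $h,h'$, then $w(A)w(B)\leq w(A\vee B)w(A\wedge B)$ for all
finite sets $A,B$. Here $w(A)=\sum_{h\in A}w(h)$, and
$A\vee B=\{h\vee h' \mid h\in A,\ h'\in B\}$, and similarly for
$A \wedge B$.

\begin{lemma}
\label{lem:monotone}
Let $g,g':S\to\ZZ$, and let $u,v\in V$.
\begin{enumerate}
\item[(i)] $Z(g)Z(g')\leq Z(g\vee g')Z(g\wedge g')$.
\item[(ii)] If $g\leq g'$ and $Z(g),Z(g')>0$, then
$\PP_g(h(v)\geq r)\leq\PP_{g'}(h(v)\geq r)$ for all $r$.
\item[(iii)] The distribution of $h(v)-h(u)$ is log-concave.
\end{enumerate}
\end{lemma}

\begin{proof}
Along any edge, the increments of $h\vee h'$ and $h\wedge h'$ lie
between those of $h$ and $h'$, and have the same sum. Thus
\eqref{eqn:lattice} follows from log-concavity. We now apply the
Ahlswede--Daykin theorem, considering only functions of positive weight.

For (i), let $A$ and $B$ be the sets of extensions of $g$ and $g'$.
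For (ii), do the same, but include in $A$ only those $h$ with
$h(v)\geq r$. Then the members of $A\wedge B$ extend $g$, and the
members of $A\vee B$ extend $g'$ and are at least $r$ at $v$.
For (iii), we may assume $u\neq v$. Given $r<s$, apply (i) with
$S=\{u,v\}$, $(g(u),g(v))=(0,s)$ and $(g'(u),g'(v))=(1,r+1)$.
The differences for $g$, $g'$, $g\vee g'$, $g\wedge g'$ are $s$, $r$,
$s-1$, $r+1$ respectively.
\end{proof}

The key lemma says that when one boundary increment is raised, the
change can be absorbed by a single other boundary increment. This is a
form of the stochastic covering property of Pemantle and Peres
\cite{PP}. We build the coupling one vertex at a time, as in the
disagreement percolation of van den Berg and Maes \cite{BM}, choosing
the vertices by following an interface.

\begin{lemma}
\label{lem:coupling}
Suppose the events $X_i=c$ and $X_i=c+1$ both have positive probability.
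There is a coupling of $X=(X_1,\dots,X_n)$ conditioned on the first
event with a copy $X'$ conditioned on the second, such that
$X'-X=e_i-e_j$ for a random index $j\neq i$. Here $e_1,\dots,e_n$ is the
standard basis of $\ZZ^n$.
\end{lemma}

\begin{proof}
We may assume $i=1$. Adding an edge whose weight is identically $1$ does
not change the model, so we may also assume that the graph triangulates
the disc bounded by the outer cycle. (Join a new vertex in the outer
face to all of $v_1,\dots,v_n$, extend to a maximal plane graph, and
delete the new vertex.)

We maintain a set $S$ of \defn{revealed} vertices, and functions
$g,g':S\to\ZZ$ such that
\begin{equation}
\label{eqn:invariant}
   Z(g)>0,\qquad Z(g')>0,\qquad g\leq g'\leq g+1.
\end{equation}
The \defn{colour} of $v\in S$ is $g'(v)-g(v)\in\{0,1\}$. Initially
$S=\{v_0,v_1\}$, with $g(v_0)=g'(v_0)=0$, $g(v_1)=c$ and $g'(v_1)=c+1$.

A new vertex $v$ is revealed as follows. By
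Lemma~\ref{lem:monotone}(ii), the law of $h(v)$ under $\PP_{g'}$ lies
stochastically between the laws of $h(v)$ and $h(v)+1$ under $\PP_g$.
Sample $g(v)$ and $g'(v)$ from the laws of $h(v)$ under $\PP_g$ and
$\PP_{g'}$, by evaluating the two quantile functions at the same fresh
uniform random variable. Then \eqref{eqn:invariant} still holds.
Whatever the history, the average of the new $\PP_g$ is the old $\PP_g$,
and likewise for $g'$. We may therefore reveal vertices in any adaptive
order and stop at any stage: if we then draw $h$ from $\PP_g$ and $h'$
from $\PP_{g'}$, coupled in any way, then $h$ and $h'$ have the two
conditional laws in the statement.

Call an edge \defn{mixed} if its ends are revealed and have different
colours. Enter the disc through the mixed edge $v_0v_1$. On entering a
triangle through a mixed edge, reveal the third vertex if necessary. The
triangle now has exactly two mixed edges; leave through the other one.
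Colours never change, each edge lies in at most two triangles, and
$v_0v_1$ lies in only one. Hence, as in the proof of Sperner's lemma,
the walk never revisits a triangle, and it leaves the disc through a
boundary edge $v_{j-1}v_j$ with $j\neq1$. At this point we stop
revealing vertices.

Joining the midpoints of the successive edges crossed gives a simple arc
$\gamma$, which cuts the disc in two. Let $U$ be the set of vertices on
the same side as $v_1$. The boundary vertices in $U$ are
$v_1,\dots,v_{j-1}$. Each newly revealed vertex was adjacent to an
earlier vertex of each colour, so every revealed vertex is joined to
$v_0$ or $v_1$ by a path of its own colour. Since $\gamma$ meets only
mixed edges, it follows that $g'=g+\one_U$ on $S$.

Thus $h\mapsto h+\one_U$ is a bijection from extensions of $g$ to
extensions of $g'$. It changes the increment only along edges that meet
$\gamma$, and both ends of such an edge are in $S$. So it multiplies all
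weights by the same positive constant, and therefore carries $\PP_g$ to
$\PP_{g'}$. Draw $h$ from $\PP_g$ and put $h'=h+\one_U$. Then
$X'-X=e_1-e_j$.
\end{proof}

The passage to negative association is the induction of Feder and Mihail
\cite{FM}, adapted to integer-valued variables.

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Suppose $F$ is an increasing function of the boundary increments other
than $X_i$. The support of $X_i$ is an interval, by
Lemma~\ref{lem:monotone}(iii), and $\EE[F\mid X_i=c]$ is nonincreasing
on this interval, by Lemma~\ref{lem:coupling}. Hence
\begin{equation}
\label{eqn:regression}
   \Cov(F,\one_{X_i\geq c})\leq0 \quad\text{for all $c$},
   \qquad\text{and}\qquad \Cov(F,X_i)\leq 0.
\end{equation}

Now let $F$ and $G$ be increasing functions of $(X_i)_{i\in I}$ and
$(X_i)_{i\notin I}$ respectively. We prove $\Cov(F,G)\leq0$ by induction
on the number of height functions of positive probability. If $X_i$ is
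constant for all $i\in I$, there is nothing to prove. Otherwise, since
$X_1+\dots+X_n=0$, \eqref{eqn:regression} gives
\[
   \sum_{i\in I}\Cov(F,X_i)=-\sum_{i\notin I}\Cov(F,X_i)\geq0.
\]
Up to an additive constant, $X_i$ is the sum of the indicators of those
events $X_i\geq c$ whose probability is neither $0$ nor $1$. So there is
such an event $E$, with $i\in I$, for which $\Cov(F,\one_E)\geq0$. By
\eqref{eqn:regression}, $\Cov(G,\one_E)\leq0$. We have
\begin{align*}
  \Cov(F,G)={}&\PP(E)\,\Cov(F,G\mid E)+\PP(E^c)\,\Cov(F,G\mid E^c)\\
  &+\frac{\Cov(F,\one_E)\,\Cov(G,\one_E)}{\PP(E)\,\PP(E^c)}\,.
\end{align*}
The last term is nonpositive. Conditioning on $E$ or $E^c$ multiplies
one edge weight by the indicator of a half line, and gives a planar
height model with fewer height functions. By induction, the first two
terms are nonpositive too.
\end{proof}

Consider the distributions on $\{0,1\}^n$ that occur as the law of $n$
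consecutive boundary increments of a planar height model. (The outer
cycle may be longer than $n$.) We say that a distribution on $\{0,1\}^n$
is \defn{planar} if it lies in the closure of this set.

\begin{proposition}
\label{prop:class}
The class of planar distributions is closed under limits, restriction to
an interval of coordinates, external fields, and conditioning on the
value of a coordinate. Every planar distribution is negatively
associated and has a Rayleigh generating polynomial.
\end{proposition}

\begin{proof}
The first two closure properties are immediate. A field multiplies the
weight of the $i$th boundary edge by $r\mapsto x_i^r$, which preserves
log-concavity; and it acts continuously on distributions. Conditioning
is a limit of fields. Negative association is a closed condition, so it
follows from Theorem~\ref{thm:planar}. Finally, in the field $\boldx$,
the covariance of coordinates $i$ and $j$ is
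$-x_ix_j\,\Delta_{ij}f(\boldx)/f(\boldx)^2$. Hence $\Delta_{ij}f\geq0$
on $\RR_{>0}^n$, and on its closure.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The exclusion process}
\label{sec:asep}

We work first with a finite, discrete-time version of ASEP. Let $n=2N$,
and let $\Omega$ be the set of $\eta\in\{0,1\}^n$ with exactly $N$ ones.
Put $\eta^+=(1,\dots,1,0,\dots,0)$ and $\eta^-=(0,\dots,0,1,\dots,1)$ in
$\Omega$. Fix $b_1,b_2\in[0,1]$. The \defn{gate} $R_i$ acts on sites $i$
and $i+1$: it changes $10$ to $01$ with probability $b_1$, changes $01$
to $10$ with probability $b_2$, and otherwise does nothing. We regard
distributions as column vectors, so on the two sites, in the basis
$00,10,01,11$, a gate has matrix
\[
  R=\begin{pmatrix}1&&\\&Q&\\&&1\end{pmatrix},
  \qquad
  Q=\begin{pmatrix}1-b_1&b_2\\ b_1&1-b_2\end{pmatrix}.
\]
Start from $\eta^+$, and for each pair $1\leq r,s\leq N$, apply the gate
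$R_{N+s-r}$ at step $r+s-1$. Gates at the same step act on disjoint
pairs of sites. Let $\nu$ be the law of the final configuration. This is
the law of the outgoing edges of the \defn{stochastic six-vertex model}
\cite{GS, BCG} on an $N\times N$ square with step boundary data.

It helps to place red tokens on sites $1,\dots,N$ and blue tokens on the
remaining sites, and to let every gate exchange the tokens on its two
sites, regardless of what the particles do. The gate indexed by $(r,s)$
then moves the $r$th red token from the right past the $s$th blue token
from the left. In particular, each gate finds a red token on its left
site and a blue token on its right site, and at the end the blue tokens
are on sites $1,\dots,N$.

\begin{theorem}
\label{thm:sixvertex}
If $b_1+b_2\leq1$, then $\nu$ is planar.
\end{theorem}

For the next three lemmas, assume $0<b_2<b_1$ and $b_1+b_2<1$, and put
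\[
   \tau:=\frac{b_2}{b_1}\,,\qquad
   a:=\tau\,\frac{1-b_2}{1-b_1}\,,\qquad
   \sigma:=a\tau\,.
\]
Since $b_1(1-b_1)-b_2(1-b_2)=(b_1-b_2)(1-b_1-b_2)>0$, we have
\begin{equation}
\label{eqn:order}
   0<\sigma<\tau<a<1.
\end{equation}
For $\alpha\in\RR$, define four matrices $L_{00}(\alpha)$,
$L_{11}(\alpha)$, $L_{10}(\alpha)$, $L_{01}(\alpha)$, with rows and
columns indexed by integers $m\geq0$, by
\begin{equation}
\label{eqn:L}
\begin{aligned}
  L_{00}(\alpha)_{m,m}&=1-\alpha\tau^m, &\qquad
  L_{10}(\alpha)_{m,m+1}&=\alpha(1-\sigma\tau^m),\\
  L_{11}(\alpha)_{m,m}&=\alpha-\sigma\tau^m, &
  L_{01}(\alpha)_{m+1,m}&=1-\tau^{m+1},
\end{aligned}
\end{equation}
all other entries being zero. Up to normalization, these are the higher
spin six-vertex weights \cite{Borodin}, and $\sigma$ is the square of
the spin parameter. The next lemma is their Yang--Baxter equation, which
is well known and valid for any $\sigma$. We verify it in our
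conventions.

\begin{lemma}
\label{lem:YB}
Let $M(\alpha,\beta)$ be the $4\times4$ array whose entry in row
$\eta_1\eta_2$ and column $\xi_1\xi_2$ is the matrix
$L_{\eta_1\xi_1}(\alpha)L_{\eta_2\xi_2}(\beta)$. If
$(1-b_1)\alpha=(1-b_2)\beta$, then
$R\,M(\alpha,\beta)=M(\beta,\alpha)\,R$.
\end{lemma}

\begin{proof}
The hypothesis and the relation $b_2=\tau b_1$ give
\begin{gather}
\label{eqn:columns}
  Q\binom{\alpha}{\beta}=\binom{\beta}{\alpha},\qquad
  Q\binom{\tau}{1}=\binom{\tau}{1},\\
\label{eqn:rows}
  (1,1)\,Q=(1,1),\qquad (\alpha,\tau\beta)\,Q=(\beta,\tau\alpha),\\
\label{eqn:middle}
  Q\begin{pmatrix}0&\tau\alpha\\ \beta&0\end{pmatrix}
  =\begin{pmatrix}0&\tau\beta\\ \alpha&0\end{pmatrix}Q.
\end{gather}
Divide $M(\alpha,\beta)$ into blocks in the same way as $R$. The four
corner blocks are symmetric in $\alpha$ and $\beta$, as required. Write
$z=\tau^m$. The nonzero matrix entries of the four side blocks are as
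follows:
\begin{align*}
 &\text{column $00$, entry $(m,m+1)$:} &&
   (1-\sigma z)\Big[\tbinom{\alpha}{\beta}
   -\alpha\beta z\tbinom{\tau}{1}\Big],\\
 &\text{column $11$, entry $(m+1,m)$:} &&
   (1-\tau z)\Big[\tbinom{\alpha}{\beta}
   -\sigma z\tbinom{\tau}{1}\Big],\\
 &\text{row $00$, entry $(m+1,m)$:} &&
   (1-\tau z)\big[(1,1)-z(\beta,\tau\alpha)\big],\\
 &\text{row $11$, entry $(m,m+1)$:} &&
   (1-\sigma z)\big[\alpha\beta(1,1)-\sigma z(\beta,\tau\alpha)\big].
\end{align*}
For these blocks, the identity follows from \eqref{eqn:columns} and
\eqref{eqn:rows}. The matrices in the central block are diagonal, with
$(m,m)$ entries
\[
 \begin{pmatrix}
 (\alpha-\sigma z)(1-\beta z)&\alpha(1-\sigma z)(1-\tau z)\\
 \beta(1-z)(1-\sigma z/\tau)&(1-\alpha z)(\beta-\sigma z)
 \end{pmatrix};
\]
this is correct also for $m=0$, where $1-z=0$. Expanding in $z$, we get
\[
 \binom{\alpha}{\beta}(1,1)
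 -z(\sigma+\alpha\beta)\begin{pmatrix}1&0\\0&1\end{pmatrix}
 -z\Big(1+\frac{\sigma}{\tau}\Big)
   \begin{pmatrix}0&\tau\alpha\\ \beta&0\end{pmatrix}
 +\frac{\sigma z^2}{\tau}\binom{\tau}{1}(\beta,\tau\alpha).
\]
By \eqref{eqn:columns}--\eqref{eqn:middle}, each of the four terms
satisfies the identity separately.
\end{proof}

For $\balpha=(\alpha_1,\dots,\alpha_n)$, define a matrix $T_\balpha$,
indexed by $\Omega$, by
\[
  T_\balpha(\eta,\xi):=
  \big(L_{\eta_1\xi_1}(\alpha_1)\dotsm
  L_{\eta_n\xi_n}(\alpha_n)\big)_{0,0}\,.
\]
In other words, let $m_i:=\sum_{l\leq i}(\eta_l-\xi_l)$ be the gap
between the lattice paths with steps $\eta$ and $\xi$, so that
$m_0=m_n=0$. Then $T_\balpha(\eta,\xi)=0$ unless all $m_i\geq0$, in
which case
\begin{equation}
\label{eqn:T}
   T_\balpha(\eta,\xi)=\prod_{i=1}^n
   L_{\eta_i\xi_i}(\alpha_i)_{m_{i-1},m_i}\,.
\end{equation}
Thus $T_\balpha$ is triangular with respect to the partial order in
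which one path lies weakly above another. The highest path is $\eta^+$
and the lowest is $\eta^-$. Let
\[
  T:=T_{(\tau,\dots,\tau,a,\dots,a)},\qquad
  T':=T_{(a,\dots,a,\tau,\dots,\tau)},
\]
where each value is repeated $N$ times.

\begin{lemma}
\label{lem:limit}
As $K\to\infty$, the probability distribution on $\Omega$ proportional
to $\eta\mapsto T^K(\eta,\eta^-)$ converges to $\nu$.
\end{lemma}

\begin{proof}
Write $\delta_\eta$ for the point mass at $\eta$, and let $C$ be the
product of all the gates, so that $\nu=C\delta_{\eta^+}$. Attach the
parameter $a$ to each red token and $\tau$ to each blue token. Since
$(1-b_1)a=(1-b_2)\tau$, Lemma~\ref{lem:YB} shows that
$R_iT_\balpha=T_{\balpha'}R_i$ whenever
$(\alpha_i,\alpha_{i+1})=(a,\tau)$, where $\balpha'$ is $\balpha$ with
these two entries exchanged. Applying this to each gate in turn gives
$CT'=TC$. As $\eta^+$ is the highest path,
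$T'\delta_{\eta^+}=\Lambda\delta_{\eta^+}$, where
$\Lambda=(a-\sigma)^N(1-\tau)^N$. Therefore $T\nu=\Lambda\nu$.

By \eqref{eqn:order}, $T$ has nonnegative entries. Its eigenvalues are
its diagonal entries
\[
   T(\eta,\eta)=\prod_{i=1}^n(1-\alpha_i)\cdot
   \prod_{i\,:\,\eta_i=1}\frac{\alpha_i-\sigma}{1-\alpha_i}>0,
\]
where $\balpha=(\tau,\dots,\tau,a,\dots,a)$.
The fraction is strictly larger for $\alpha_i=a$ than for
$\alpha_i=\tau$. So the largest diagonal entry occurs only at
$\eta=\eta^-$, and it equals $\Lambda$. Hence $\Lambda$ is a simple
eigenvalue that exceeds all others in absolute value, and
$\Lambda^{-K}T^K\delta_{\eta^-}$ converges to a multiple of $\nu$. By
triangularity, the $\eta^-$ coordinate of this vector is $1$ for every
$K$, so the multiple is not zero.
\end{proof}

So far the exact value $\sigma=a\tau$ has played no role. Its purpose is
to make the weights \eqref{eqn:L} factor, for both $\alpha=\tau$ and
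$\alpha=a$. For $m\geq0$, define
\[
  \varphi(m):=\prod_{r=1}^m\frac{1-a\tau^r}{1-\tau^r}\,,\qquad
  \psi(m):=(1-a)\prod_{r=1}^m\frac{1-\tau^r}{1-a\tau^{r-1}}\,,
\]
and put $\varphi(m)=\psi(m)=0$ for $m<0$.

\begin{lemma}
\label{lem:factor}
The functions $\varphi$ and $\psi$ are log-concave. If
$\eta,\xi\in\{0,1\}$, and $m$ and $m'=m+\eta-\xi$ are nonnegative, then
\begin{align*}
   L_{\eta\xi}(\tau)_{m,m'}&=\tau^\eta\,\varphi(m')\,\psi(m+1-\xi),\\
   L_{\eta\xi}(a)_{m,m'}&=a^\eta\,\varphi(m')\,\psi(m+\eta).
\end{align*}
\end{lemma}

\begin{proof}
For $r\geq1$, the ratio $\varphi(r)/\varphi(r-1)$ is $(1-ay)/(1-y)$ at
$y=\tau^r$, and $\psi(r)/\psi(r-1)$ is $(1-\tau y)/(1-ay)$ at
$y=\tau^{r-1}$. Since $\tau<a<1$, both are increasing in $y$, and hence
decreasing in $r$. This proves log-concavity. The products telescope to
give
\[
   \varphi(m')\psi(m')=1-a\tau^{m'},\qquad
   \varphi(m')\psi(m'+1)=1-\tau^{m'+1}.
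\]
Thus for $\eta\xi=00,11,10,01$, the right side of the first formula is
\[
  1-\tau^{m+1},\qquad \tau(1-a\tau^m),\qquad
  \tau(1-a\tau^{m+1}),\qquad 1-\tau^m,
\]
and the right side of the second is
\[
  1-a\tau^{m},\qquad a(1-\tau^{m+1}),\qquad
  a(1-a\tau^{m+1}),\qquad 1-\tau^m.
\]
Since $\sigma=a\tau$, these agree with \eqref{eqn:L}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sixvertex}]
First suppose $0<b_2<b_1$ and $b_1+b_2<1$. Let $\alpha_i=\tau$ for
$i\leq N$ and $\alpha_i=a$ for $i>N$. Fix $K\geq1$, and take a
rectangular grid with rows $j=0,\dots,K$, numbered from the top, and
columns $i=0,\dots,n$. Write $h_j(i)$ for the height in row $j$ and
column $i$. We use the following edges and weights.
\begin{itemize}
\item
\emph{Horizontal edges.} For $j<K$, the increment $r=h_j(i)-h_j(i-1)$
has weight $\alpha_i^r$ if $r\in\{0,1\}$, and $0$ otherwise. For $j=K$,
the weight is the indicator of $r=\eta^-_i$.
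\item
\emph{Vertical edges.} The gap $m=h_j(i)-h_{j+1}(i)$ has weight
$\varphi(m)$ if $0<i<n$. For $i\in\{0,n\}$, the weight is the indicator
of $m=0$.
\item
\emph{Diagonal edges.} The square between rows $j,j+1$ and columns
$i-1,i$ gets one diagonal, with weight
\[
 \begin{cases}
  \psi\big(h_j(i-1)-h_{j+1}(i)+1\big)&\quad\text{if $i\leq N$,}\\
  \psi\big(h_j(i)-h_{j+1}(i-1)\big)&\quad\text{if $i>N$.}
 \end{cases}
\]
\end{itemize}
Each square has only one diagonal, so this is a plane graph, and all the
weights are log-concave.

A height function of positive weight is determined, up to a constant, by
the increment sequences $\eta^0,\dots,\eta^K$ of its rows. These lie in
$\Omega$, and $\eta^K=\eta^-$. If $m=h_j(i-1)-h_{j+1}(i-1)$, then the
two arguments of $\psi$ above are $m+1-\eta^{j+1}_i$ and $m+\eta^j_i$.
Therefore, by \eqref{eqn:T}, Lemma~\ref{lem:factor} and the fact that
$\varphi(0)=1$, the weight of the height function is
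\[
   T(\eta^0,\eta^1)\,T(\eta^1,\eta^2)\dotsm T(\eta^{K-1},\eta^-).
\]
This is positive when every $\eta^j=\eta^-$. So we have a planar height
model, in which the law of the increments along the top row is
proportional to $T^K(\,\cdot\,,\eta^-)$. By Lemma~\ref{lem:limit}, $\nu$
is planar.

Next suppose $0<b_1<b_2$ and $b_1+b_2<1$. A history of the process has
probability
\[
   b_1^{n_1}\,b_2^{n_2}\,(1-b_1)^{n_3}\,(1-b_2)^{n_4},
\]
where $n_1,n_2,n_3,n_4$ count the gates at which $10\to01$, $01\to10$,
$10\to10$, $01\to01$. Let $\eta$ be the final configuration. Then
$n_1-n_2=\sum_i i(\eta_i-\eta_i^+)$. The number of particles that share
a site with a blue token starts at $0$, rises by one at a gate of the
third kind, falls by one at a gate of the fourth kind, and is otherwise
unchanged. So $n_3-n_4=\eta_1+\dots+\eta_N$. It follows that exchanging
$b_1$ and $b_2$ changes $\nu$ only by an external field. By the first
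case and Proposition~\ref{prop:class}, $\nu$ is planar.

All remaining cases are limits of these two, as $\nu$ depends
continuously on $(b_1,b_2)$.
\end{proof}

It remains to pass to continuous time. The required limit is known
\cite{BCG, Aggarwal}; the case we need has a short proof, which we
include. Let $J_t(i):=\sum_{l>i}\eta_t(l)$ be the number of ASEP
particles to the right of site $i$.

\begin{lemma}
\label{lem:converge}
Let $b_1=pt/N$ and $b_2=qt/N$. Let $\eta$ have law $\nu$, with the sites
relabelled $-N+1,\dots,N$, and put $J(i)=\sum_{l>i}\eta_l$. For every
finite interval $I$, as $N\to\infty$, the law of
$(\eta_i,J(i))_{i\in I}$ converges to that of
$(\eta_t(i),J_t(i))_{i\in I}$.
\end{lemma}

\begin{proof}
For large $N$, we can implement the gates by marking each one
independently with a right arrow (probability $b_1$), a left arrow
(probability $b_2$), or nothing. An arrow moves a particle across its
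bond in the indicated direction, if this is possible. ASEP is
constructed in the same way, from independent Poisson processes of
arrows on each bond, with rates $p$ and $q$.

The bond $(i,i+1)$ has gates at steps $|i|+1,|i|+3,\dots,2N-1-|i|$.
Place step $s$ at time $st/2N$. Then the arrows on any fixed finite set
of bonds converge in law to these Poisson processes on $[0,t]$. In both
models, different bonds are independent, and each is free of arrows with
probability at least some $\theta>0$ that does not depend on $N$. So
with probability at least $1-2(1-\theta)^d$, on each side of $I$ one of
the $d$ nearest bonds is free of arrows. On this event, the final
configuration on $I$ and the numbers $J(i)$, $i\in I$, are determined by
the order and directions of the arrows on a fixed finite set of bonds.
Let $N\to\infty$, and then let $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asep}]
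In Lemma~\ref{lem:converge}, we have $b_1+b_2\leq1$ for large $N$. By
Theorem~\ref{thm:sixvertex}, the law of $(\eta_t(i))_{i\in I}$ is
therefore a limit of restrictions of planar distributions. Hence it is
planar, and every assertion follows from Proposition~\ref{prop:class}.
\end{proof}

\begin{remark}
\label{rmk:notstable}
One cannot replace ``Rayleigh'' by ``stable'' in
Theorem~\ref{thm:asep}. If the generating polynomial of
$\eta_t(1),\dots,\eta_t(d)$ is stable, then setting all variables equal
gives a real-rooted polynomial, so $\eta_t(1)+\dots+\eta_t(d)$ has the
law of a sum of independent Bernoulli variables. If this held for all
$d$ along a sequence $t\to\infty$, then any limit law of $J_t(0)$ along
that sequence, after centring and dividing by $t^{1/3}$, would be
Gaussian or degenerate. For $p>q$, the limit is instead an affine image
of the GUE Tracy--Widom distribution \cite{TW}.
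\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Loose ends}
\label{sec:misc}

Negative association gives
$\EE\prod_{i\in A}e^{\theta\eta_t(i)}\leq
\prod_{i\in A}\EE\, e^{\theta\eta_t(i)}$
for all $\theta\in\RR$ and all finite $A\subset\ZZ$. Thus the number of
ASEP particles in an arbitrary finite set obeys the same
Chernoff--Hoeffding bounds as a sum of independent variables, uniformly
in $p$, $q$ and $t$.

The height model also tells us about the currents $J_t(i)$ themselves.

\begin{corollary}
For ASEP started from the step configuration, the distribution of
$J_t(i)$ is log-concave, and so is that of the number of particles in
any finite interval. For any sites $i_1,\dots,i_d$, the joint
probability mass function $P$ of $J_t(i_1),\dots,J_t(i_d)$ satisfies
$P(g)P(g')\leq P(g\vee g')P(g\wedge g')$.
\end{corollary}

\begin{proof}
In the model used to prove Theorem~\ref{thm:sixvertex}, the number of
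particles of the top row to the right of $i$ is $h_0(n)-h_0(i)$. For
this model, with or without an external field, the statements follow
from parts (iii) and (i) of Lemma~\ref{lem:monotone}. They are preserved
by the limits in Theorem~\ref{thm:sixvertex} and
Lemma~\ref{lem:converge}.
\end{proof}

Theorem~\ref{thm:asep} also passes to the continuum.

\begin{corollary}
Let $\mathcal{A}$ be the Airy$_2$ process, or the Hopf--Cole solution of
the KPZ equation with narrow wedge initial data at a fixed positive
time. For any $u_0<u_1<\dots<u_d$, the increments
$\mathcal{A}(u_l)-\mathcal{A}(u_{l-1})$, $1 \leq l \leq d$, are
negatively associated.
\end{corollary}

\begin{proof}
The increments of $i\mapsto J_t(i)$ over consecutive intervals are the
negatives of sums of disjoint sets of occupation variables, so they are
negatively associated. This is unaffected by multiplying $J_t$ by a
constant, adding a deterministic function, or rescaling space. By these
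operations, $J_t$ can be made to converge in finite-dimensional
distributions to the Airy$_2$ process, with $q=0$ (see \cite{MQR}), and
to the solution of the KPZ equation, with $q/p\to1$ \cite{ACQ}. Negative
association can be tested on bounded continuous increasing functions, so
it is preserved by weak limits.
\end{proof}

\bigskip

Next we consider ASEP on the sites $1,\dots,n$, with $p=1$ and
$0\leq q\leq1$, between reservoirs of densities $\lambda$ and $\rho$. At
site $1$, particles enter at rate $\lambda$ and leave at rate
$q(1-\lambda)$. At site $n$, they leave at rate $1-\rho$ and enter at
rate $q\rho$.

\begin{theorem}
If $0\leq\rho<\lambda\leq1$, then the stationary distribution of this
process is planar. In particular, it is negatively associated, and its
generating polynomial is Rayleigh.
\end{theorem}

\begin{proof}
The chain is irreducible, so by continuity we may assume
$0<\rho<\lambda<1$. We use the matrix ansatz of Derrida, Evans, Hakim
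and Pasquier \cite{DEHP}. Suppose that matrices $D,E$, a row vector $W$
and a column vector $Y$ satisfy
\begin{gather*}
   DE-qED=D+E,\\
   W\big(\lambda E-q(1-\lambda)D\big)=W,\qquad
   \big((1-\rho)D-q\rho E\big)Y=Y.
\end{gather*}
Then the stationary probability of $\eta$ is proportional to
$W\prod_{i=1}^n\big(\eta_iD+(1-\eta_i)E\big)\,Y$, provided these
products converge absolutely and are not all zero.

The following solution is a form of the one found by Enaud and Derrida
\cite{ED}. Let $[m]=1+q+\dots+q^{m-1}$ for $m\geq1$, and $[m]=0$ for
$m\leq0$. Put $u=(1-\lambda)/\lambda$ and $v=\rho/(1-\rho)$. With all
indices at least $1$, take
\[
  D_{m,m}=D_{m,m+1}=E_{m,m}=E_{m,m-1}=[m],\qquad
  W_m=u^m,\qquad Y_m=[m]v^m,
\]
and let the other entries be zero. Each relation follows from the
identity $[m+1]-q[m]=1$ for $m\geq0$, and the products converge because
$uv<1$. So the stationary probability of $\eta$ is proportional to
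\[
   \sum u^{m_0}v^{m_n}\,[m_0][m_1]\dotsm[m_n],
\]
where the sum is over integer sequences with
$\eta_i-(m_i-m_{i-1})\in\{0,1\}$ for all $i$.

Take a ladder graph with $n+1$ rungs, on which the top increments are
$\eta_i$ and the height differences across the rungs are $m_i$. Give
every horizontal edge the indicator of $\{0,1\}$ as its weight. Give the
rungs the weight $[m]$, multiplied by $u^m$ on the first rung and by
$v^m$ on the last. These weights are log-concave. Restricting $m_0$ to a
finite interval $1\leq m_0\leq K$ gives a planar height model, and we
let $K\to\infty$.
\end{proof}

\bigskip

We now return to total nonnegativity. The proof of
\cite[Theorem 1.1]{Purbhoo} works equally well with ``planar'' in place
of ``stable''.

\begin{proposition}
\label{prop:grassmannian}
Let $M$ be a real $n\times k$ matrix of rank $k$, $n \geq 2$, whose
maximal minors are nonnegative. The distribution on $k$-element subsets
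of $\{1,\dots,n\}$ proportional to these minors is planar.
\end{proposition}

\begin{proof}
We use two facts recalled in \cite[Section 3]{Purbhoo}. The column space
of $M$ is a limit of column spaces of matrices
$A\left(\begin{smallmatrix}I_k\\0\end{smallmatrix}\right)$ with $A$
totally positive. By the Loewner--Whitney theorem, such an $A$ is a
product of positive diagonal matrices, and of elementary matrices that
add $c>0$ times a row to an adjacent row.

A point mass is planar, and a diagonal matrix acts as an external field.
Adding $c$ times row $i+1$ to row $i$ acts on the generating polynomial
by substituting $x_{i+1}+cx_i$ for $x_{i+1}$, in those monomials that do
not contain $x_i$. To realize this in a height model, add a vertex
$v_i'$ in the outer face, adjacent to $v_{i-1}$, $v_i$ and $v_{i+1}$,
which replaces $v_i$ on the boundary. Give the two new boundary edges
the indicator of $\{0,1\}$ as their weight. Give $h(v_i')-h(v_i)$ weight
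$1$ at $0$, weight $c$ at $1$, and weight $0$ elsewhere. The value $1$
is possible only when $(X_i,X_{i+1})=(0,1)$, and it changes this pair to
$(1,0)$, as required. To add row $i$ to row $i+1$, use $-1$ in place of
the value $1$.
\end{proof}

Thus the totally nonnegative Grassmannian lies in both the planar and
the stable class. Neither class contains the other.
Remark~\ref{rmk:notstable} gives planar distributions that are not
stable. The polynomial $\frac14(x_1+x_3)(x_2+x_4)$ is stable, but it
gives positive probability to $1001$ and $0110$, and none to the
pointwise maximum of these two paths, $1010$. By
Lemma~\ref{lem:monotone}(i), it is not planar.

We leave two questions open. The first is whether $\nu$ is negatively
associated when $b_1+b_2>1$; in that range \eqref{eqn:order} fails. The
second is whether, for $p>q$, Theorem~\ref{thm:asep} extends to initial
product measures whose densities decrease from left to right. The
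derivative computed in the introduction has the right sign for these
measures, but the proof of Lemma~\ref{lem:limit} uses the fact that the
step is an eigenvector of the transfer matrix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
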